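\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{slogan}[lemma]{Slogan}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\THH}{\mathsf{THH}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\tc}{\mathsf{tc}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\CAlg}{\mathsf{CAlg}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ol}{\overline}

\begin{document}

\title{The chromatic spheres split off iterated algebraic K-theory}
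\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every prime and every height $n$, the $E(n)$-local sphere is a direct summand of the $E(n)$-localized $m$-fold iterated algebraic K-theory of any nonzero commutative ring spectrum, once $m$ exceeds a bound depending only on $n$. This extends to all heights the splitting of the image of $J$ from the K-theory of the integers. The splitting comes from the geometry of the trace: we use the torus-invariance of the $n$-fold trace to show that its values in Morava E-theory of height $n$ depend only on the underlying discrete ring with $p$ inverted.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}

The algebraic K-theory of a commutative ring spectrum $R$ is again a commutative ring spectrum, so one may form the iterates
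\[
\K^{(0)}(R):=R,\qquad \K^{(m+1)}(R):=\K(\K^{(m)}(R)).
\]
A single iteration already produces the first chromatic layer of the sphere spectrum out of arithmetic. If $p$ is an odd prime and $\ell$ is a prime that topologically generates $\ZZ_p^\times$, then Quillen's computation \cite{Qui} identifies $L_{K(1)}\K(\FF_\ell)$ with $L_{K(1)}\Sph$. Hence the $K(1)$-local sphere is a retract of $L_{K(1)}\K(\ZZ)$.

The higher layers are absent from the K-theory of every discrete ring \cite{Mit}. The redshift theorems \cite{AR,HW,Yua,BSY} show that iterating K-theory brings them in, in the sense that the iterates become nonzero at ever greater heights. But nonvanishing says little about how much of the sphere appears. Morava E-theory is also nonzero at its height, and its unit kills every stable stem of positive degree. Higher topological cyclic homology \cite{BCD,CDD} was introduced to study the chromatic content of the iterates, and Angelini-Knoll \cite{AK} has conjectured that they detect the Greek letter families.

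In this paper, we show that each chromatic localization of the sphere appears in its entirety, as a direct summand, after finitely many iterations. It does not matter which nonzero ring one starts from. The reason can be put informally as follows.

\begin{slogan}\label{slogan}
The dimension of a vector bundle on a connected scheme is a priori a function, but it is in fact an integer. In the same way, at any given chromatic height, the dimension of a sufficiently categorified vector bundle is in fact an element of the sphere spectrum. Taking dimensions therefore splits the unit of iterated K-theory.
\end{slogan}

\subsection{The geometry of the iterated trace}

Ayala--Mazel-Gee--Rozenblyum \cite{AMR} describe the trace in geometric terms. A vector bundle on $X=\operatorname{Spec}A$ gives a function on the free loopspace of $X$, the trace of its monodromy, and this function is invariant under the circle group $\TT$. Its restriction to the constant loops is the dimension of the bundle. We thus have a natural map of commutative ring spectra
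\[
\tau_A:\K(A)\longrightarrow\THH(A)\longrightarrow A,
\]
which we call the \bit{dimension map}. These maps organize the iterates into a tower
\begin{equation}\label{tower}
\cdots\longrightarrow\K^{(3)}(A)\longrightarrow\K^{(2)}(A)\longrightarrow\K(A)\longrightarrow A,
\end{equation}
whose transition maps are the $\tau_{\K^{(m)}(A)}$. We write $\tau^n_A:\K^{(n)}(A)\to A$ for the composite of the last $n$ of them.

The $n$-fold trace is a function on the space of maps from an $n$-torus to $X$, and it is invariant under $\TT^n$. After a complex orientation is introduced, this invariance exhibits $\tau^n$ as the constant term of a power series in $n$ variables.

The constant term of a power series can be read off after its variables are inverted. In one variable, the resulting ring of Laurent series is, up to completion, the ring of $\TT$-fixedpoints of a Tate construction $(-)^{tC_p}$. This is the same Tate construction that receives the cyclotomic structure maps of $\THH$, and for the rings we will use it lowers chromatic height by one. So if we start at height $n$ and invert the $n$ variables in turn, the dimension is computed by a trace for a ring of height zero. At that point $p$ may be inverted, after which $p$-adic K-theory sees only $\pi_0$.

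\subsection{Main theorems}

Fix a prime $p$. We write $E_n$ for Morava E-theory of height $n$, and $L_n$ for $E(n)$-localization, with $L_0$ being rationalization. Our first theorem makes the preceding paragraph precise.

\begin{maintheorem}[The rigidity of the iterated trace (proved in Part~\ref{part.one})]\label{thm.rigid}
Let $n\geq1$. For connective commutative ring spectra $B$, there is a natural map of spectra $\theta_B$ that makes the square
\[
\begin{tikzcd}[column sep=1.6cm]
\K^{(n)}(B)\arrow{r}{\tau_B^n}\arrow{d}&B\arrow{d}\\
L_{K(n)}\K^{(n)}\bigl(\pi_0B[\tfrac1p]\bigr)\arrow[dashed]{r}{\theta_B}&L_{K(n)}(E_n\otimes B)
\end{tikzcd}
\]
commute.
\end{maintheorem}

To state the remaining theorems, we introduce two constants.
\begin{itemize}
\item For $n\geq1$, let $I_n$ be the fiber of the unit $L_n\Sph\to E_n$. By a theorem of Hopkins--Ravenel (\cite[Chapter 8]{Rav}; see also \cite[Theorem 4.18]{Mat}), the map $I_n^{\otimes\nu}\to L_n\Sph$ is null for some $\nu\geq1$. We write $\nu(p,n)$ for the least such $\nu$.
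\item For $n\geq0$, we set
\[
d(p,n):=1+\sum_{i=1}^n i\cdot\nu(p,i).
\]
\end{itemize}
We denote all unit maps by $\eta$.

\begin{maintheorem}[Dimensions lie in the sphere (proved in \S\ref{sec.split})]\label{thm.tower}
Let $n\geq0$ and $d=d(p,n)$, and let $B$ be a connective commutative ring spectrum with $\pi_0B=\ZZ$. Then there is a factorization
\[
\begin{tikzcd}
L_n\K^{(d)}(B)\arrow{rr}{\tau_B^d}\arrow[dashed]{rd}[swap]{\rho}&&L_nB\\
&L_n\Sph\arrow{ru}[swap]{\eta}
\end{tikzcd}
\]
with $\rho\circ\eta\simeq\id$. Moreover, the unit maps exhibit the $L_n$-localization of the tower \eqref{tower} for $B$ as pro-constant, with value $L_n\Sph$.
\end{maintheorem}

This is the precise form of Slogan~\ref{slogan}. It yields our main result.

\begin{maintheorem}[The splitting (proved in \S\ref{sec.split})]\label{thm.split}
Let $n\geq0$ and $d=d(p,n)$, and let $R$ be any nonzero commutative ring spectrum.
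\begin{enumerate}
\item For every $m\geq d+2$, the unit
\[
L_n\Sph\longrightarrow L_n\K^{(m)}(R)
\]
admits a retraction. If $R=\ZZ$, then $m\geq d$ suffices.
\item For every $m\geq2d+2$, the retraction can be chosen to be a map of $H_\infty$-rings.
\end{enumerate}
\end{maintheorem}

Finally, the $K(n)$-local sphere remains a summand after applying the cyclotomic trace. We write $\tc(A):=\tau_{\geq0}(\TC(A)^\wedge_p)$, and $\tc^{(m)}$ for its iterates.

\begin{maintheorem}[The splitting for $\TC$ (proved in \S\ref{sec.tc})]\label{thm.tc}
For $n\geq1$ and $m>n\cdot\nu(p,n)$, the unit
\[
L_{K(n)}\Sph\longrightarrow L_{K(n)}\tc^{(m)}(\FF_p)
\]
admits a retraction.
\end{maintheorem}

\subsection{Miscellaneous remarks}

\begin{remark}
The constants are explicit at large primes. If $p>n+1$, then the category of $E(n)_*E(n)$-comodules has injective dimension $n^2+n$ \cite[\S2]{Pst}. Hence any composite of $n^2+n+1$ maps of $E(n)$-local spectra, each zero on $E(n)$-homology, is null. This gives $\nu(p,n)\leq n^2+n+1$, and so
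\[
d(p,n)\leq1+\sum_{i=1}^n i(i^2+i+1).
\]
Only finitely many primes remain, so $d(p,n)$ is bounded in terms of $n$ alone. In the other direction, $\K^{(m)}(\ZZ)$ is $K(n)$-acyclic for $m<n$, by Lemma~\ref{lem.purity} applied to $\ZZ\to0$.
\end{remark}

\begin{remark}
Since $L_n$ is smashing, Theorem~\ref{thm.split} shows that every $E(n)$-local spectrum $Y$ is naturally a retract of $Y\otimes\K^{(m)}(R)$. It also shows that one fixed iterate of the K-theory of any field detects, all at once, every element of $\pi_*\Sph$ that is nonzero in $\pi_*L_n\Sph$. This includes every such member of the first $n$ Greek letter families, and every such product of them.

The closest earlier detection result that we know of above height one is due to Angelini-Knoll \cite{AK}. It finds part of the divided $\beta$-family in the twice-iterated K-theory of suitable finite fields, with finite coefficients. His conjecture predicts that $n$ iterations suffice for the $n$th family. We obtain a stronger conclusion from more iterations, and do not prove that sharp count.
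\end{remark}

\begin{remark}
Two ideas in our proof are taken from elsewhere. The first is Yuan's observation \cite{Yua} that the residual circle action on $A^{tC_p}$ gives a ring map from $\K(A^{tC_p})$ to $(A^{tC_p})^{h\TT}$. He used this to prove that the K-theory of Lubin--Tate theory and the iterated K-theory of fields are nonzero at the expected heights. The second is the purity theorem of Land--Mathew--Meier--Tamme and Clausen--Mathew--Naumann--Noel \cite{LMMT,CMNN}. Our contribution is to run an iterate of Yuan's construction naturally in an auxiliary ring $B$, and to recover the dimension map from it as a constant term. This turns a nonvanishing statement into a nilpotence statement.
\end{remark}

\begin{remark}
We do not know whether the retraction can be made $\mathbb{E}_\infty$, or whether Theorem~\ref{thm.split} holds for the telescopic localization $L_n^f$. Our use of the Hopkins--Ravenel theorem confines the argument to $L_n$. A related telescopic question at height two is the subject of the recent report \cite{DHLY}.
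\end{remark}

\subsection{Outline}

\begin{itemize}
\item Part~\ref{part.one} proves Theorem~\ref{thm.rigid}. We construct torus-equivariant traces in \S\ref{sec.trace}, study iterated Tate constructions in \S\ref{sec.tate}, and combine the two in \S\ref{sec.rigid}.
\item Part~\ref{part.two} draws the consequences. We treat one height at a time in \S\ref{sec.height}, prove Theorems~\ref{thm.tower} and~\ref{thm.split} in \S\ref{sec.split}, and prove Theorem~\ref{thm.tc} in \S\ref{sec.tc}.
\end{itemize}

\subsection{Notation and conventions}

\begin{enumerate}
\item We work with $\infty$-categories. We write $\Sp$ for spectra and $\CAlg$ for commutative (that is, $\mathbb{E}_\infty$) ring spectra. Objects of $\mathcal{C}$ with an action of $G$ form $\mathcal{C}^{BG}$, and $\ev:X^{hG}\to X$ is the forgetful map.
\item $\K(A)$ is the connective K-theory of perfect $A$-modules. If $A$ is connective, then $\K_0(A)=\K_0(\pi_0A)$. In particular, $\K$ preserves the class of connective commutative ring spectra with $\pi_0=\ZZ$.
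\item We use the Morava E-theory of the Honda formal group over $\FF_{p^n}$. It is a commutative ring spectrum \cite{GH}, with $\pi_*E_n=W(\FF_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ and $|u|=2$.
\item For $i\geq1$, $T(i)$ is the telescope of a $v_i$-self map of a finite spectrum of type $i$, and $T(0):=\Sph[1/p]$. For $i\geq1$, a $p$-adic equivalence is a $T(i)$-equivalence, a $T(i)$-equivalence is a $K(i)$-equivalence, and bounded-above spectra are $T(i)$-acyclic.
\end{enumerate}

\part{The rigidity of the iterated trace}\label{part.one}

Throughout this part, we fix a height $n\geq1$.

\section{Torus-equivariant traces}\label{sec.trace}

In this section, we lift the dimension map to homotopy fixedpoints. It is essential that we allow the torus to act nontrivially on the ring.

\subsection{One circle}

The Dennis trace refines to a natural map $\K(A)\to\THH(A)^{h\TT}$ in $\CAlg$ \cite{BGT}. Moreover, $\THH:\CAlg\to\CAlg^{B\TT}$ is left adjoint to the forgetful functor \cite{MSV}. So for $D\in\CAlg^{B\TT}$, the counit $\THH(D)\to D$ gives a map
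\[
\tr_D:\K(D)\longrightarrow\THH(D)^{h\TT}\longrightarrow D^{h\TT}.
\]
Here $\K(D)$ and $\THH(D)$ are formed from the underlying ring of $D$. The map $\tr_D$ is natural in $D\in\CAlg^{B\TT}$. If $A$ has the trivial action, then the counit is restriction to constant loops, and so $\ev\circ\tr_A\simeq\tau_A$.

\subsection{Several circles}

Let $D\in\CAlg^{B\TT^k}$, and let $\TT_k\subset\TT^k$ be the last factor. By naturality, the map $\K(D)\to D^{h\TT_k}$ is equivariant for the remaining factor $\TT^{k-1}$. Starting from $\tr^1:=\tr$, we define the \bit{$k$-fold trace} inductively as the composite
\[
\tr_D^k:\K^{(k)}(D)\xrightarrow{\K^{(k-1)}(\tr_D)}\K^{(k-1)}(D^{h\TT_k})\xrightarrow{\tr^{k-1}}(D^{h\TT_k})^{h\TT^{k-1}}\simeq D^{h\TT^k}.
\]
It is natural in $D\in\CAlg^{B\TT^k}$.

\begin{lemma}\label{lem.trivial}
If $A$ has the trivial $\TT^k$-action, then $\ev\circ\tr_A^k\simeq\tau_A^k$.
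\end{lemma}

\begin{proof}
We induct on $k$. The map $\ev:A^{h\TT_k}\to A$ is $\TT^{k-1}$-equivariant. So we have
\[
\ev\circ\tr_A^k\simeq\ev\circ\tr_A^{k-1}\circ\K^{(k-1)}(\tau_A)\simeq\tau_A^{k-1}\circ\K^{(k-1)}(\tau_A)\simeq\tau_A\circ\tau_{\K(A)}^{k-1}=\tau_A^k,
\]
by the naturality of $\tr^{k-1}$, the inductive hypothesis, and the naturality of $\tau^{k-1}$, respectively.
\end{proof}

\section{Iterated Tate constructions}\label{sec.tate}

In this section, we produce the rings with torus action to which the $n$-fold trace will be applied. We show in \S\ref{subsec.const} that their fixedpoints retain the dimension, and in \S\ref{subsec.height} that the rings themselves have height zero.

\subsection{The construction}

Let $e:=\tau_{\geq0}E_n$, and let $\cM$ be the $\infty$-category of connective $p$-complete $e$-modules. For $X\in\cM$, we give $X$ the trivial $\TT$-action and set
\[
\Phi(X):=\tau_{\geq0}\bigl(X^{tC_p}\bigr),
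\]
with its residual action of $\TT/C_p\cong\TT$. We use three facts from \cite{NS}.
\begin{enumerate}
\item The Tate construction is lax symmetric monoidal, compatibly with the residual action and with the map $(-)^{hC_p}\to(-)^{tC_p}$ \cite[\S I.3]{NS}.
\item For a spectrum $X$ with $\TT$-action, there is a natural cofiber sequence $\Sigma X_{h\TT}\to X^{h\TT}\to X^{t\TT}$ \cite[Corollary I.4.3]{NS}.
\item If $X$ is moreover bounded below, then $X^{tC_p}$ is $p$-complete, and the map
\[
X^{h\TT}\simeq(X^{hC_p})^{h(\TT/C_p)}\longrightarrow(X^{tC_p})^{h(\TT/C_p)}
\]
factors naturally through $X^{t\TT}$ and exhibits its target as the $p$-completion of $X^{t\TT}$ \cite[Lemmas I.2.9 and II.4.2]{NS}.
\end{enumerate}
Thus $\Phi$ is a functor $\cM\to\cM^{B\TT}$. The composite $X\to X^{hC_p}\to X^{tC_p}$ lifts to a natural equivariant map $\iota:X\to\Phi(X)$, whose source has the trivial action. If $X$ is a commutative $e$-algebra, then $\iota$ is a map in $\CAlg^{B\TT}$.

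Iterating, we obtain a functor $\Phi^k:\cM\to\cM^{B\TT^k}$ and a natural equivariant map $\iota^k:X\to\Phi^k(X)$. In $\Phi^k(X)=\Phi(\Phi^{k-1}X)$, the last circle acts residually and the first $k-1$ circles act by functoriality. Each Tate construction is taken with respect to a trivial $C_p$-action.

\subsection{Constant terms}\label{subsec.const}

\begin{lemma}\label{lem.const}
For each $k\geq1$, there is a natural transformation
\[
c^k:\Phi^k(X)^{h\TT^k}\longrightarrow X
\]
of functors $\cM\to\Sp$, together with a natural homotopy $c^k\circ(\iota^k)^{h\TT^k}\simeq\ev$.\footnote{The map $c^k$ is not multiplicative. On homotopy groups, $c^1$ extracts the constant term of a Laurent series.}
\end{lemma}

\begin{proof}
We begin with $k=1$. For a spectrum $X$ with trivial action, consider the composite
\[
\Sigma B\TT_+\otimes X\simeq\Sigma X_{h\TT}\longrightarrow X^{h\TT}\xrightarrow{\ \ev\ }X.
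\]
This is a natural transformation between colimit-preserving endofunctors of $\Sp$. It is therefore of the form $\gamma\otimes X$ for a single map $\gamma:\Sigma B\TT_+\otimes\Sph\to\Sph$. The image of $\gamma$ in $\pi_1(e^{h\TT})$ vanishes, because $e^{h\TT}$ has even homotopy groups. Fix a nullhomotopy. For an $e$-module $X$, the action map is a natural retraction of $X\to e\otimes X$. So we obtain a nullhomotopy of $\gamma\otimes X$ that is natural in $X\in\cM$.

By fact (2), $\ev$ now extends naturally over $X^{t\TT}$. Since $X$ is $p$-complete, fact (3) extends it further to a natural map
\[
(X^{tC_p})^{h(\TT/C_p)}\longrightarrow X.
\]
We define $c^1$ by precomposing with the map on fixedpoints induced by $\Phi(X)\to X^{tC_p}$. By construction, $c^1\circ\iota^{h\TT}$ is the composite
\[
X^{h(\TT/C_p)}\longrightarrow(X^{hC_p})^{h(\TT/C_p)}\simeq X^{h\TT}\xrightarrow{\ \ev\ }X.
\]
The first map is pullback along the pointed map $B\TT\to B(\TT/C_p)$, so this composite is $\ev$.

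For $k>1$, put $Z:=\Phi^{k-1}(X)$. By naturality, the map $c^1:\Phi(Z)^{h\TT_k}\to Z$ and its accompanying homotopy are $\TT^{k-1}$-equivariant. We set $c^k:=c^{k-1}\circ(c^1)^{h\TT^{k-1}}$, and the required homotopy follows by induction.
\end{proof}

\subsection{The loss of height}\label{subsec.height}

The next lemma is a form of the familiar blueshift property of Tate constructions. We give a direct proof, since we need it for these particular connective rings.

\begin{lemma}\label{lem.blue}
The ring $\Phi^n(e)$ is $T(i)$-acyclic for every $i\geq1$.
\end{lemma}

\begin{proof}
Choose a complex orientation $t\in\pi_{-2}(e^{h\TT})$. Write its $p$-series as
\[
[p](t)=\sum_{j\geq1}a_jt^j,\qquad a_j\in\pi_{2j-2}(e),
\]
and put $v_k:=a_{p^k}$, so that $v_0=p$. As for any formal group law, we have $a_j\in(v_0,\dots,v_{k-1})$ whenever $j<p^k$. Let us say that a commutative $e$-algebra $A$ satisfies $(*_k)$ if every $a_j$ lies in the ideal $(v_0,\dots,v_k)\subset\pi_*A$.

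The ring $e$ satisfies $(*_n)$. Indeed, $v_n$ is $u^{p^n-1}$ times a unit of $\pi_0e$, so it divides $a_j$ in $\pi_*e=(\pi_0e)[u]$ for all $j\geq p^n$.

We claim that if $A\in\cM$ satisfies $(*_k)$ with $k\geq1$, then $\Phi(A)$ satisfies $(*_{k-1})$. Express each $a_j$ as a homogeneous linear combination of $v_0,\dots,v_k$. Do this without using $v_k$ when $j<p^k$, and use $a_{p^k}=v_k$ when $j=p^k$. In the graded ring $\pi_*(A^{h\TT})=(\pi_*A)[[t]]$, we then have
\[
[p](t)=\sum_{l<k}v_l\,g_l(t)+v_k\,t^{p^k}\bigl(1+h(t)\bigr).
\]
Here $h(t)$ has degree zero and no constant term, so $1+h(t)$ is a unit. The ring map $A^{h\TT}\to A^{hC_p}\to A^{tC_p}$ sends $[p](t)$ to zero and $t$ to a unit. Hence
\[
v_k=\sum_{l<k}v_l\,w_l\qquad\text{for some }w_l\in\pi_{2p^k-2p^l}(A^{tC_p}).
\]
The $w_l$ have positive degree, so this relation holds in $\pi_*\Phi(A)$. This proves the claim.

It follows that $D:=\Phi^n(e)$ satisfies $(*_0)$: its $p$-series vanishes modulo $p$. Now let $i\geq1$, and let $\mathfrak m\subset\pi_0E_i$ be the maximal ideal. Over $\pi_*(E_i\otimes D)$, the formal group laws coming from the two factors are isomorphic. Modulo $\mathfrak m$, one of them has height exactly $i$ and the other has vanishing $p$-series. So $\mathfrak m$ generates the unit ideal. Thus $(E_i/\mathfrak m)\otimes D\simeq0$, that is, $D$ is $K(i)$-acyclic. By the nilpotence theorem, a $K(i)$-acyclic ring spectrum is $T(i)$-acyclic \cite[Lemma 2.3]{LMMT}.
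\end{proof}

\section{Rigidity}\label{sec.rigid}

In this section, we recall which maps of rings are invisible to $T(n)$-local iterated K-theory, and then prove Theorem~\ref{thm.rigid}.

\subsection{Purity}

The \bit{purity theorem} \cite{LMMT,CMNN} states that for $i\geq1$, if a map of ring spectra $A\to A'$ is both a $T(i-1)$-equivalence and a $T(i)$-equivalence, then $\K(A)\to\K(A')$ is a $T(i)$-equivalence.\footnote{It is usually stated for nonconnective K-theory. The difference is bounded above, and hence $T(i)$-acyclic.} Induction on $k$ gives the following.

\begin{lemma}\label{lem.purity}
Let $a\geq0$. If a map $A\to A'$ in $\CAlg$ is a $T(i)$-equivalence for all $i\geq a$, then $\K^{(k)}(A)\to\K^{(k)}(A')$ is a $T(i)$-equivalence for all $i\geq a+k$.\qed
\end{lemma}

\begin{lemma}\label{lem.trunc}
For any connective $B\in\CAlg$, the map
\[
\K^{(n)}\bigl(B[\tfrac1p]\bigr)\longrightarrow\K^{(n)}\bigl(\pi_0B[\tfrac1p]\bigr)
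\]
is a $T(n)$-equivalence.
\end{lemma}

\begin{proof}
Put $A:=B[1/p]$. We recall the classical argument that $\K(A)\to\K(\pi_0A)$ is a $p$-adic equivalence. It is an isomorphism on $\pi_0$. The fiber of $BGL(A)\to BGL(\pi_0A)$ is simply connected and its homotopy groups are $\ZZ[1/p]$-modules, so it is $\FF_p$-acyclic. The induced map of plus constructions is therefore an $\FF_p$-homology equivalence of simple spaces, and hence a $p$-adic equivalence. Now apply Lemma~\ref{lem.purity} to $\K(A)\to\K(\pi_0A)$, with $a=1$ and $k=n-1$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm.rigid}}

Write $L:=L_{K(n)}$. For connective $B\in\CAlg$, we define
\[
Y_B:=(e\otimes B)^\wedge_p\qquad\text{and}\qquad D_B:=\Phi^n(Y_B)\in\CAlg^{B\TT^n}.
\]
Both are functorial in $B$, and there is a natural equivalence $LY_B\simeq L(E_n\otimes B)$. We have equivariant ring maps $B\to Y_B\to D_B$, where $B$ and $Y_B$ carry trivial actions.

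Consider the diagram
\[
\begin{tikzcd}[column sep=1.2cm]
\K^{(n)}(B)\arrow{r}\arrow{d}[swap]{\tr^n}&\K^{(n)}(Y_B)\arrow{r}\arrow{d}[swap]{\tr^n}&\K^{(n)}(D_B)\arrow{d}{\tr^n}\\
B^{h\TT^n}\arrow{r}\arrow{d}[swap]{\ev}&Y_B^{h\TT^n}\arrow{r}\arrow{d}[swap]{\ev}&D_B^{h\TT^n}\arrow{ld}{c^n}\\
B\arrow{r}&Y_B
\end{tikzcd}
\]
The squares commute by naturality, and the triangle commutes by Lemma~\ref{lem.const}. By Lemma~\ref{lem.trivial}, the left column composes to $\tau_B^n$. So the composite of $\tau_B^n$ with $B\to Y_B$ is naturally homotopic to the top row of the commutative diagram
\[
\begin{tikzcd}[column sep=1.2cm]
\K^{(n)}(B)\arrow{r}\arrow{d}&\K^{(n)}(D_B)\arrow{r}{c^n\circ\tr^n}\arrow{d}{\beta}&Y_B\\
\K^{(n)}\bigl(B[\tfrac1p]\bigr)\arrow{r}{j}\arrow{d}[swap]{\alpha}&\K^{(n)}\bigl(D_B[\tfrac1p]\bigr)\\
\K^{(n)}\bigl(\pi_0B[\tfrac1p]\bigr)
\end{tikzcd}
\]
The map $L\alpha$ is an equivalence by Lemma~\ref{lem.trunc}.

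The ring $D_B$ is an algebra over $\Phi^n(e)$, so it is $T(i)$-acyclic for all $i\geq1$ by Lemma~\ref{lem.blue}. The same is true of $D_B[1/p]$. Hence $D_B\to D_B[1/p]$ is a $T(i)$-equivalence for all $i\geq0$. By Lemma~\ref{lem.purity} with $a=0$ and $k=n$, the map $L\beta$ is an equivalence as well.

We may therefore define
\[
\theta_B:=L(c^n\circ\tr^n)\circ(L\beta)^{-1}\circ Lj\circ(L\alpha)^{-1}.
\]
This is natural in $B$, and the two diagrams show that it has the required property.\qed

\part{The splitting}\label{part.two}

For a ring spectrum $A$, we write $\ol A$ for the cofiber of its unit $\Sph\to A$. A ring map $f$ induces a map $\ol f$ of these cofibers. Our goal is to show that long composites in the tower \eqref{tower} induce locally null maps on them.

\section{One height at a time}\label{sec.height}

\subsection{Positive height}

Let $n\geq1$, and write $L:=L_{K(n)}$ and $E:=E_n$. We call a map of spectra $X\to Y$ \bit{$E$-null} if the composite $X\to Y\to L(E\otimes Y)$ is null.

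\begin{proposition}\label{prop.null}
Let $\Lambda$ be $\Sph$ or $\Sph^\wedge_p$, and let $\Lambda\to B$ be a map of connective commutative ring spectra that is an isomorphism on $\pi_0$. Then
\[
\ol{\tau_B^n}:\ol{\K^{(n)}(B)}\longrightarrow\ol B
\]
is $E$-null.
\end{proposition}

\begin{proof}
Put $X:=\K^{(n)}(B)$. Since $\pi_0\Lambda=\pi_0B$ and $L(E\otimes\Lambda)\simeq E$, we may form the composite
\[
\chi:X\longrightarrow L\K^{(n)}\bigl(\pi_0B[\tfrac1p]\bigr)\simeq L\K^{(n)}\bigl(\pi_0\Lambda[\tfrac1p]\bigr)\xrightarrow{\ \theta_\Lambda\ }E.
\]
Theorem~\ref{thm.rigid} gives two properties of this map.
\begin{enumerate}
\item The map $\chi$ is unital. Indeed, its restriction to $\K^{(n)}(\Lambda)$ is $\tau_\Lambda^n$ followed by the ring map $\Lambda\to E$.
\item The composite $X\xrightarrow{\tau_B^n}B\to L(E\otimes B)$ is $\chi$ followed by the unit $E\to L(E\otimes B)$. This is the naturality of $\theta$ with respect to $\Lambda\to B$.
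\end{enumerate}
Let $g:\ol X\to L(E\otimes\ol B)$ be the map that we must show to be null. By (2), its restriction to $X$ is null. So the composite of $E$-module maps
\[
L(E\otimes X)\xrightarrow{\ q\ }L(E\otimes\ol X)\xrightarrow{\ \tilde g\ }L(E\otimes\ol B)
\]
is null, where $q$ is the projection and $\tilde g$ is the $E$-linear extension of $g$. By (1), the $E$-linear extension of $\chi$ is a retraction of $E\to L(E\otimes X)$. Hence $q$ has a section. Therefore $\tilde g$ is null, and so is $g$.
\end{proof}

\begin{lemma}\label{lem.nilp}
A composite of $\nu(p,n)$ maps that are $E$-null becomes null after applying $L$.
\end{lemma}

\begin{proof}
Put $\nu:=\nu(p,n)$, and let the maps be $X_\nu\to\cdots\to X_0$. The fiber of $LY\to L(E\otimes Y)$ is $L(I_n\otimes Y)$. So each map $LX_j\to LX_{j-1}$ lifts to $L(I_n\otimes X_{j-1})$. Tensoring these lifts with powers of $I_n$ and composing them, we factor $LX_\nu\to LX_0$ through $L(I_n^{\otimes\nu}\otimes X_0)\to LX_0$. This last map is null by the definition of $\nu$.
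\end{proof}

\subsection{Height zero}

Here a single iteration suffices, again because constant terms can be read off from Laurent series.

\begin{lemma}\label{lem.rational}
If $B\in\CAlg$ is connective with $\pi_0B=\ZZ$, then $\ol{\tau_B}$ is rationally null.
\end{lemma}

\begin{proof}
Put $A:=B\otimes\QQ$, with the trivial action. Periodic cyclic homology of a connective $\QQ$-algebra depends only on its $\pi_0$ \cite{Goo}, so the unit $\QQ^{t\TT}\to\THH(A)^{t\TT}$ is an equivalence. The composite
\[
\K(A)\xrightarrow{\ \tr_A\ }A^{h\TT}\longrightarrow A^{t\TT}
\]
factors through $\THH(A)^{t\TT}$. So on homotopy groups, its image lies in the subring $\QQ((t))\subset(\pi_*A)((t))$. The map $\tau_A$ is obtained by taking the coefficient of $t^0$, and it therefore vanishes in positive degrees. By naturality, $\tau_B$ vanishes on rational homotopy in positive degrees.

Both $B$ and $\K(B)$ have $\pi_0=\ZZ$. Hence the rational homotopy groups of $\ol B$ and $\ol{\K(B)}$ are the positive-degree parts of those of $B$ and $\K(B)$. A map of rational spectra that is zero on homotopy groups is null.
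\end{proof}

\section{The chromatic spheres}\label{sec.split}

In this section, we assemble the heights and deduce the splitting.

\subsection{Assembling the heights}

\begin{lemma}\label{lem.fracture}
Let $n\geq1$, and let $X\xrightarrow{f}Y\xrightarrow{g}Z$ be maps of spectra. If $L_{n-1}f$ and $L_{K(n)}g$ are null, then $L_n(gf)$ is null.
\end{lemma}

\begin{proof}
Let $M_n$ be the fiber of $L_n\to L_{n-1}$. By the first hypothesis, $L_nf$ lifts to $M_nY$. The chromatic fracture square gives $M_n\simeq M_nL_{K(n)}$, so $M_ng$ is null by the second hypothesis.
\end{proof}

\begin{proposition}\label{prop.local}
Let $n\geq0$ and $d=d(p,n)$. If $B\in\CAlg$ is connective with $\pi_0B=\ZZ$, then $L_n\ol{\tau_B^d}$ is null.
\end{proposition}

\begin{proof}
Every iterate $\K^{(m)}(B)$ satisfies the same hypothesis as $B$. We induct on $n$, the case $n=0$ being Lemma~\ref{lem.rational}.

For $n\geq1$, put $r:=n\cdot\nu(p,n)$ and $d':=d(p,n-1)$, so that $d=r+d'$ and
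\[
\tau_B^d=\tau_B^r\circ\tau_{\K^{(r)}(B)}^{d'}.
\]
On cofibers of units, the right-hand factor is $L_{n-1}$-locally null by induction. The left-hand factor is the composite of the maps $\tau^n_{\K^{(jn)}(B)}$ for $0\leq j<\nu(p,n)$. So on cofibers of units it is $K(n)$-locally null, by Proposition~\ref{prop.null} and Lemma~\ref{lem.nilp}. We conclude by Lemma~\ref{lem.fracture}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm.tower}}

Since $\tau_B^d$ is unital, the square
\[
\begin{tikzcd}
L_n\K^{(d)}(B)\arrow{r}\arrow{d}[swap]{\tau_B^d}&L_n\ol{\K^{(d)}(B)}\arrow{d}\\
L_nB\arrow{r}&L_n\ol B
\end{tikzcd}
\]
induces the identity of $L_n\Sph$ on horizontal fibers, and so it is a pullback. By Proposition~\ref{prop.local}, its right vertical map is null. A nullhomotopy gives an equivalence
\[
L_n\K^{(d)}(B)\simeq L_n\Sph\oplus L_n\ol{\K^{(d)}(B)}.
\]
Under it, the unit is the inclusion of the first summand, and $\tau_B^d$ is the projection to that summand followed by $\eta$. We take $\rho$ to be this projection.

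Proposition~\ref{prop.local} also applies to each $\K^{(m)}(B)$. So every $d$-fold composite in the tower $\{L_n\ol{\K^{(m)}(B)}\}_m$ is null. This tower is therefore pro-zero, which is the final assertion.\qed

\subsection{The proof of Theorem~\ref{thm.split}}

If $A\to A'$ is a map in $\CAlg$, then a retraction of $L_n\Sph\to L_nA'$ restricts to a retraction of $L_n\Sph\to L_nA$. If the former is an $H_\infty$-map, then so is the latter. Applying this to the dimension maps, we see that it suffices to treat the least value of $m$ in each assertion.

The ring $\K_0(R)$ is nonzero, because $\tau_R$ maps it to the nonzero ring $\pi_0R$. Choose a map from it to a field $F$. This gives a map $\K(R)\to\K_0(R)\to F$ in $\CAlg$, and hence a map
\[
\K^{(2)}(R)\longrightarrow B_0:=\K(F).
\]
The ring $B_0$ is connective with $\pi_0B_0=\ZZ$. Assertion (1) now follows from Theorem~\ref{thm.tower}, applied to $B_0$ and to $\ZZ$.

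For (2), put $B:=\K^{(d)}(B_0)$ and $X:=L_n\K^{(d)}(B)$. The ring $X$ receives a map from $L_n\K^{(2d+2)}(R)$. So it suffices to show that the retraction $\rho:X\to L_n\Sph$ given by Theorem~\ref{thm.tower} for $B$ is an $H_\infty$-map.

Let $P_k:=((-)^{\otimes k})_{h\Sigma_k}$, and let $\mu_k:P_k(A)\to A$ denote the structure maps of a commutative ring spectrum $A$. Both $\eta:L_n\Sph\to L_nB$ and $\eta\circ\rho\simeq\tau_B^d$ underlie maps in $\CAlg$. Therefore
\[
\eta\circ\rho\circ\mu_k\simeq\mu_k\circ P_k(\eta\circ\rho)\simeq\eta\circ\mu_k\circ P_k(\rho).
\]
By Theorem~\ref{thm.tower} applied to $B_0$, this map $\eta$ has a retraction. Cancelling it gives $\rho\circ\mu_k\simeq\mu_k\circ P_k(\rho)$ for all $k$.\qed

\section{Iterated topological cyclic homology}\label{sec.tc}

In this section, we prove Theorem~\ref{thm.tc} by comparing the iterates of $\tc$ with those of $\K$.

Let $\mathcal P\subset\CAlg$ be the full subcategory of connective $p$-complete rings $B$ for which $\Sph^\wedge_p\to B$ is an isomorphism on $\pi_0$. The cyclotomic trace induces an equivalence
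\[
\K(B)^\wedge_p\xrightarrow{\ \sim\ }\tc(B)
\]
for $B=\FF_p$ and for $B=\ZZ_p$ \cite{HM}. It does so for every $B\in\mathcal P$ as well, since the cofiber of the $p$-completed cyclotomic trace of a connective ring depends only on its $\pi_0$ \cite{DGM}. All these rings have $\K_0=\ZZ$. So $\tc$ preserves $\mathcal P$, and $\tc(\FF_p)\in\mathcal P$. For $B\in\mathcal P$, the map $\tau_B$ extends over the $p$-completion to a ring map $\hat\tau_B:\tc(B)\to B$.

Fix $B\in\mathcal P$. We define comparison maps $\kappa_k:\K^{(k)}(B)\to\tc^{(k)}(B)$ by letting $\kappa_0$ be the identity and $\kappa_{k+1}$ be $\K(\kappa_k)$ followed by $p$-completion. By the naturality of $\tau$, they commute with the dimension maps. By the purity theorem and induction, $\kappa_k$ is a $T(i)$-equivalence for all $i\geq k$. In particular, $\kappa_n$ is a $K(n)$-equivalence. So Proposition~\ref{prop.null}, with $\Lambda=\Sph^\wedge_p$, shows that
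\[
\ol{\hat\tau_B^n}:\ol{\tc^{(n)}(B)}\longrightarrow\ol B
\]
is $E_n$-null.

Now let $r:=n\cdot\nu(p,n)$ and $m>r$, and take $B:=\tc^{(m-r)}(\FF_p)\in\mathcal P$. Applying the above to the iterates of $B$, we find by Lemma~\ref{lem.nilp} that $\ol{\tc^{(m)}(\FF_p)}\to\ol B$ is $K(n)$-locally null. The connecting map $\ol{\tc^{(m)}(\FF_p)}\to\Sigma\Sph$ factors through it, and so is $K(n)$-locally null too. Thus the unit of $L_{K(n)}\tc^{(m)}(\FF_p)$ admits a retraction.\qed

\end{document}
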